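\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QAC}{\mathsf{QAC}}
\newcommand{\BQAC}{\mathsf{BQAC}}
\newcommand{\EQAC}{\mathsf{EQAC}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ACC}{\mathsf{ACC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\BQNCwf}{\mathsf{BQNC}^0_{\mathrm{wf}}}
\newcommand{\qp}{\mathsf{q}}
\newcommand{\Copy}{\mathsf{Copy}}
\newcommand{\DDH}{\mathsf{DDH}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\eps}{\varepsilon}

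\begin{document}

\title{With Many Copies of the Input, $\QAC^0$ Equals $\TC^0$\\ (at Quasi-Polynomial Size)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Grier, Morris, and Wu showed that $\QAC^0$ circuits simulate $\TC^0$ once they receive polynomially many copies of the input. We turn this containment into a characterization: at quasi-polynomial size, $\QAC^0$ with copies decides exactly the languages of $\TC^0$, whether or not error is allowed. The new direction is a worst-case classical simulation. Every $\QAC^0$ circuit of depth $d$ is simulated by a threshold circuit of depth $d+2$ and quasi-polynomial size.

The quasi-polynomial overhead is necessary if the decisional Diffie--Hellman problem is subexponentially hard. In that case the original containment is strict and $\BQAC^0\not\subset\mathsf{P}/\mathsf{poly}$. We also lower the number of copies needed for an $n$-bit threshold gate from $n^2/\polylog(n)$ to $n/\polylog(n)$.
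\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The class $\QAC^0$ consists of constant-depth polynomial-size circuits made of single-qubit gates and generalized Toffoli gates. Moore \cite{Moo99} introduced it as a quantum counterpart of $\AC^0$. Unlike a classical circuit, a $\QAC^0$ circuit cannot freely copy a bit, and recent lower bounds show that this matters. Parity is not in $\QAC^0$ \cite{Ope26a,Ope26b}, it requires exponential size at constant depth \cite{Jer26}, and even some CNFs are out of reach \cite{SW26}.

The situation changes when the copies are supplied. Grier, Morris, and Wu \cite{GMW26a} proved that
\begin{equation}\label{eq:gmw}
\TC^0\subseteq\BQAC^0\circ\NC^0,
\end{equation}
that is, polynomially many copies of the input let $\QAC^0$ evaluate any $\TC^0$ circuit. They deduced $\BQAC^0\not\subset\AC^0[p]$, and they later removed the error from \eqref{eq:gmw} \cite{GMW26b}.

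How much further can \eqref{eq:gmw} go? Constant-depth circuits with quantum fanout can run the quantum part of Shor's algorithm \cite{CW00,HS05}, and one might hope that copies of the input give the same power. The known polynomial approximations of $\QAC^0$ do not decide this. The Fourier tail bounds of \cite{Ope26a,Jer26} concern a uniformly random input, which almost never consists of identical copies. The pointwise approximation of Sun and Wang \cite{SW26} has degree about $N^{1-2^{-d}}$ on $N$ input bits, which says nothing once $N$ is a large power of the length of one copy.

We show that $\TC^0$ is the full answer, up to quasi-polynomial changes in size. Below, the prefix $\qp$ allows size $2^{\polylog(n)}$, and ``$\circ\,\Copy$'' means that the circuit receives $2^{\polylog(n)}$ copies of its input.

\begin{theorem}[See also Theorem~\ref{thm:equal}]\label{thm:intro-equal}
$\qp\TC^0=\qp\EQAC^0\circ\Copy=\qp\BQAC^0\circ\Copy$.
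\end{theorem}

The containments from left to right follow from \cite{GMW26a,GMW26b} by padding. Our contribution is the converse. It holds on every input and adds only two layers.

\begin{theorem}[See also Theorem~\ref{thm:sim}]\label{thm:intro-sim}
Every bounded-error $\QAC$ circuit of constant depth $d$ on $N$ qubits is simulated by a threshold circuit of depth $d+2$ and size $2^{\polylog(N)}$. In particular, $\BQAC^0\circ\NC^0\subseteq\qp\TC^0$.
\end{theorem}

We know of no earlier worst-case simulation of $\QAC^0$ by quasi-polynomial-size classical circuits, even of unrestricted depth.

Theorem~\ref{thm:intro-equal} also determines which separations hold for $\QAC^0$ without copies. In \cite{GMW26a}, the separation $\BQAC^0\not\subset\ACC^0$ is derived from the hypothesis $\ACC^0\ne\TC^0$. At quasi-polynomial size the hypothesis and the conclusion are equivalent, and the same goes for any other robust class.

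\begin{corollary}[See also Corollary~\ref{cor:classes}]\label{cor:intro-classes}
Let $\mathcal C$ be a class closed under quasi-polynomial projections, such as $\qp\ACC^0$. Then $\BQAC^0\subseteq\mathcal C$ if and only if $\TC^0\subseteq\mathcal C$.
\end{corollary}

One would like equality in \eqref{eq:gmw} itself, at polynomial size. This is false under a standard assumption about the decisional Diffie--Hellman (DDH) problem. The polylogarithmic exponent in Theorem~\ref{thm:intro-sim} must then grow with the depth.

\begin{theorem}[See also Theorem~\ref{thm:ddh}]\label{thm:intro-ddh}
Suppose DDH modulo $k$-bit primes requires circuits of size $2^{k^{\Omega(1)}}$. Then for every constant $c$, some language in $\BQAC^0$ has no Boolean circuits of size $2^{\log^c n}$. In particular, the containment \eqref{eq:gmw} is strict.
\end{theorem}

On the other hand, copies cannot replace quantum fanout unless DDH has quasi-polynomial-size circuits (Corollary~\ref{cor:fanout}).

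Finally, we improve the number of copies in \eqref{eq:gmw}. The best bound given in \cite{GMW26a} for a general threshold gate on $n$ bits is $n^2/\polylog(n)$.

\begin{theorem}[See also Theorem~\ref{thm:copies}]\label{thm:intro-copies}
Every threshold function on $n$ bits is computed in $\QAC^0$, with negligible error on every input, from $n/\polylog(n)$ copies.
\end{theorem}

\subsection{Technical Overview}\label{sec:overview}

We sketch the proof of Theorem~\ref{thm:intro-sim}. Its one deep ingredient is \emph{product-projection localization}, which is due to OpenAI \cite{Ope26a}. We use Jeronimo's quantitative version \cite{Jer26} as a black box.

\paragraph{Small Matrices.}
Fix the input $x$ and pull every operator back to the start of the circuit, where the state is $\ket{0^N}$. Localization says that a pulled-back product projector maps strings of polylogarithmic Hamming weight almost entirely to strings of polylogarithmic weight. There are only quasi-polynomially many such strings. So we try to compute, layer by layer, the low-weight block of each pulled-back single-qubit projector.

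\paragraph{Active and Inactive Gates.}
A Toffoli gate is a reflection $I-2[K=0]$, where $K$ counts the qubits that violate the gate's firing condition. The low-weight block of $K$ is a sum of blocks from the previous layer. To get $[K=0]$ from $K$ by a polynomial would in general take degree about $\sqrt N$, which is too much.

We show that one number, the mean $\bra{0^N}K\ket{0^N}$, resolves this. If the mean is large, the gate acts almost as the identity on all low-weight states, and we drop it. If the mean is small, the whole low-weight block of $K$ has polylogarithmic norm, and a polynomial of polylogarithmic degree suffices. Dropping gates is not a new idea (compare the pruning in \cite{Ope26b}). What we need is a rule that is valid on every input and can be evaluated from the blocks already computed.

\paragraph{Threshold Gates.}
Which gates are active depends on $x$, so we introduce one bit $a_g$ for each gate $g$. Every matrix entry is then a polynomial of polylogarithmic degree in $x$ and the bits $a_g$. Each $a_g$ is obtained by comparing one such polynomial, involving only earlier layers, with a fixed number. Thus each quantum layer costs one layer of polynomial threshold gates.

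\subsection{Future Directions}

We do not determine the copy complexity of majority. Theorem~\ref{thm:intro-copies} gives $n/\polylog(n)$ copies. Since majority has approximate degree $\Omega(n)$ \cite{Pat92}, the degree bound of \cite{SW26} shows that depth $d$ needs $n^{1/(2^d-1)-o(1)}$ copies. We conjecture that $n^{1-o(1)}$ copies are needed at every constant depth. This would follow if every $\BQAC^0$ function on $N$ bits had approximate degree $N^{1/2+o(1)}$.

Our simulation also uses the fact that the ancillas start in a product state. Localization holds with arbitrary entangled advice, but then the mean of $K$ no longer tells us whether a gate is active. Does Theorem~\ref{thm:intro-equal} survive quantum advice?

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the base-$2$ logarithm, $|y|$ for Hamming weight, and $\|\cdot\|$ for the Euclidean or operator norm. For a Hermitian operator $K$, expressions such as $[K=0]$ and $[K>r]$ denote spectral projectors. All circuit classes are non-uniform.

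\paragraph{Classical Circuits.}
A threshold circuit has gates $\mathsf{Th}_{\ge k}(y)=1_{|y|\ge k}$ and negations. Its size is the number of wires, repeated wires are allowed, and negations do not count towards depth. The classes $\TC^0$ and $\qp\TC^0$ have constant depth and, respectively, polynomial and quasi-polynomial size.

A language $\mathcal L$ is a \emph{quasi-polynomial projection} of $\mathcal L'$ if $x\in\mathcal L\iff\pi_n(x)\in\mathcal L'$ for all $x\in\{0,1\}^n$, where $\pi_n$ has $2^{\polylog(n)}$ output bits and each is a constant or a bit of $x$.

\paragraph{Quantum Circuits.}
A $\QAC$ circuit of depth $d$ has $d$ layers of disjoint generalized Toffoli gates, with arbitrary single-qubit gates before, between, and after them. Its size is the number of qubits and gates. On input $x\in\{0,1\}^n$ it starts in $\ket{x,0^{N-n}}$ and measures one qubit. We write $\acc(x)$ for the probability of outcome $1$.

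The classes $\EQAC^0$ and $\BQAC^0$ have constant depth, polynomial size, and error $0$ and $1/3$ respectively. The class $\BQNCwf$ is the bounded-error class for circuits of one- and two-qubit gates and unbounded quantum fanout gates. In a class with $\circ\,\Copy$, the circuit need only be correct when its input consists of identical copies.

\begin{fact}[{\cite[Sections 3 and 4.2]{GMW26a}, \cite{GMW26b}}]\label{fact:gmw}
The following hold.
\begin{enumerate}
\item For each constant $c$, constant-depth $\poly(n)$-size $\QAC$ circuits exactly implement fanout on $\log^c n$ qubits, and exactly compute $\mathsf{Th}_{\ge k}$ on $n$ bits for $k\le\log^cn$.
\item Every $f\in\TC^0$ is computed exactly by constant-depth polynomial-size $\QAC$ circuits from some $m=\poly(n)$ copies of its input. Moreover, the total function $f^{\uparrow m}$, which equals $f(x)$ on $m$ copies of $x$ and $0$ elsewhere, is in $\EQAC^0$.
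\end{enumerate}
\end{fact}

\paragraph{Normal Form.}
A Toffoli gate is a reflection about a product state of its qubits. Moving all single-qubit gates to the end, as in \cite{Ros21}, we may take the circuit to be $G_d\cdots G_1$, followed by the measurement of a single-qubit projector $Q^{\mathrm{out}}$. Each layer $G_t$ is a product of gates
\[
I-2\bigotimes_{i\in g}P_{g,i}
\]
on disjoint sets of qubits $g$, where $P_{g,i}$ is a rank-one projector on qubit $i$. We identify a gate with its set $g$ and its layer.

\paragraph{Counts and Localization.}
A \emph{count} is an operator $D=\sum_i(I-\Pi_i)$, where $\Pi_i$ is a projector on qubit $i$, possibly the identity. Thus $[D=0]=\bigotimes_i\Pi_i$, and every product projector has this form.

\begin{theorem}[{\cite[Theorem 1.4]{Jer26}}]\label{thm:loc}
For every $d$ there are constants $\kappa_d>0$ and $q_d=2^{O(d)}$ with the following property. For every $\QAC$ circuit $U$ of depth at most $d$ with $G$ Toffoli gates, all counts $M,D$, and every integer $r\ge1$,
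\[
\big\|[M\ge r]\;U^\dagger[D=0]U\;[M=0]\big\|\le\exp\left(-\frac{\kappa_d\,r}{\ln^{q_d}(2+G)}\right).
\]
\end{theorem}

\paragraph{Parameters.}
In Sections~\ref{sec:gate} and~\ref{sec:sim} we fix a depth $d\ge1$, a number of qubits $N\ge2$, and an accuracy $\eps\in(0,1/2]$. Let $H=\lceil\ln^{q_d}(2+dN)/\kappa_d\rceil$, so that the bound in Theorem~\ref{thm:loc} is at most $2^{-r/H}$. Let $L\ge2$ be the least integer with
\begin{equation}\label{eq:L}
(32LN)^d\,2^{-L}\le\eps,
\end{equation}
and put
\[
\eta=2^{-L},\qquad\lambda=20HL.
\]
Then $N+1\le2^L$, $L=O_d(\log(N/\eps))$, and $\lambda=O_d(\log^{q_d+1}(N/\eps))$.

We write $\ket{\mathbf 0}=\ket{0^N}$, and $E_k$ for the projector onto the span of the strings of weight at most $k$. This span has dimension at most $(N+1)^k\le2^{Lk}$. Hence, for every operator $A$,
\begin{equation}\label{eq:frob}
\|AE_k\|\le2^{Lk/2}\max_{|y|\le k}\|A\ket y\|.
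\end{equation}

\section{Toffoli Gates on Low-Weight States}\label{sec:gate}

Throughout this section, $K=U^\dagger DU$ for a count $D$ and a $\QAC$ circuit $U$ of depth at most $d$ on $N$ qubits. The eigenvalues of $K$ are integers between $0$ and $N$. Our aim is to approximate $[K=0]$ on low-weight states.

\subsection{Two Consequences of Localization}

We apply Theorem~\ref{thm:loc} once to $U$ and once to $U^\dagger$. Expansions into product projectors like the one in the second part also appear in \cite{SW26}.

\begin{lemma}\label{lem:loc}
For all integers $j,k\ge0$ and $r\ge1$,
\begin{align}
\big\|(I-E_{k+r})\,[K=j]\,E_k\big\|&\le2^{L(j+k)-r/H},\label{eq:leak}\\
\big\|[K>j+r]\,E_k\big\|\cdot\big\|[K\le j]\,E_k\big\|&\le2^{L(j+2k)-r/H}.\label{eq:dich}
\end{align}
\end{lemma}

\begin{proof}
For a set $S$ of qubits, let $D_S$ be the count obtained from $D$ by replacing $\Pi_i$ with $I-\Pi_i$ for each $i\in S$. Put $K_S=U^\dagger D_SU$. These operators commute with $K$, and
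\[
[K=j]=\sum_{|S|=j}[K_S=0],\qquad K\preceq K_S+|S|\cdot I.
\]

For \eqref{eq:leak}, fix $y$ with $|y|\le k$, and let $M$ be the count that measures Hamming distance from $y$. Every string of weight above $k+r$ is at distance more than $r$ from $y$. So Theorem~\ref{thm:loc} gives $\|(I-E_{k+r})[K_S=0]\ket y\|\le2^{-r/H}$. Sum over the at most $2^{Lj}$ sets $S$ of size $j$ and apply \eqref{eq:frob}.

For \eqref{eq:dich}, let $P$ be any product projector and let $|S|\le j$. Apply Theorem~\ref{thm:loc} to the circuit $U^\dagger$, with $D_S$ in the role of $M$ and $P$ in the role of $[D=0]$. After conjugating by $U$, this reads $\|[K_S\ge r]\,P\,[K_S=0]\|\le2^{-r/H}$. Since $[K>j+r]\preceq[K_S\ge r]$, summing over the at most $2^{Lj}$ sets with $|S|\le j$ gives
\[
\big\|[K>j+r]\,P\,[K\le j]\big\|\le2^{Lj-r/H}.
\]
In terms of Pauli matrices, $\ket1\bra0=(X-\mathrm iY)/2$ and $\ket0\bra1=(X+\mathrm iY)/2$. Each of these is a combination of four projectors whose coefficients have total modulus $2$. So for $|y|,|z|\le k$, the operator $\ket y\bra z$ is a combination of product projectors with total modulus at most $4^k$. Therefore
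\[
\big\|[K>j+r]\ket y\big\|\cdot\big\|[K\le j]\ket z\big\|
=\big\|[K>j+r]\ket y\bra z[K\le j]\big\|\le4^k\,2^{Lj-r/H}.
\]
Apply \eqref{eq:frob} to both factors and use $4\le2^L$.
\end{proof}

\subsection{Active and Inactive Gates}

The next lemma is the core of the simulation. Its two cases overlap, so an approximation to the mean is enough to choose a valid one.

\begin{lemma}\label{lem:gate}
Let $k\ge1$ be an integer and put $\theta=\lambda k$, $k'=\lambda^3k$, and $T=2\lambda k'$. Let
\[
Z=[K=0],\qquad\mu=\bra{\mathbf0}K\ket{\mathbf0},\qquad B=E_{k'}KE_{k'}.
\]
\begin{enumerate}
\item If $\mu\ge\theta-1$, then $\|ZE_k\|\le\eta$.
\item If $\mu\le\theta+1$, then $0\preceq B\preceq T\cdot I$ and $\big\|\big((I-B/T)^{LT}-Z\big)E_k\big\|\le4\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\mu\ge\theta-1$, and put $r=\theta-2\ge18HLk$. Since $\mu\le r+N\|[K>r]\ket{\mathbf0}\|^2$, we have $\|[K>r]E_k\|\ge N^{-1/2}\ge2^{-L}$. Now \eqref{eq:dich} with $j=0$ gives
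\[
\|ZE_k\|\le2^{L+2Lk-18Lk}\le\eta.
\]

Suppose instead that $\mu\le\theta+1$. By Markov's inequality, $\|[K\le3\theta]\ket{\mathbf0}\|\ge1/2$. For an integer $h\ge\theta$, apply \eqref{eq:dich} with cutoff $h$, with $j=3\theta$, and with $r=\lambda h-3\theta\ge17HLh$. This gives
\begin{equation}\label{eq:tail}
\big\|[K>\lambda h]\,E_h\big\|\le2\cdot2^{5Lh-17Lh}\le\eta.
\end{equation}
Taking $h=k'$ shows that $\|B\|\le\lambda k'+N\eta^2\le T$. So $0\preceq B\preceq T\cdot I$, and $F=I-B/T$ is a contraction.

Put $J=\lambda\theta$, so that $k'=\lambda J$. Fix a unit vector $u$ in the range of $E_k$, and define
\[
v_j=[K=j]\,u,\qquad w_j=E_{k'}v_j\qquad(0\le j\le J).
\]
At most $N+1$ of the $v_j$ are nonzero. Taking $h=\theta$ in \eqref{eq:tail} gives $\|u-\sum_jv_j\|\le\eta$. Since $E_{k'}u=u$, also
\begin{equation}\label{eq:decomp}
\Big\|u-\sum_jw_j\Big\|\le\eta.
\end{equation}
By \eqref{eq:leak} with $r=k'-k\ge19HLJ$,
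\begin{equation}\label{eq:vw}
\|v_j-w_j\|\le2^{2LJ-19LJ}\le\eta^5.
\end{equation}
Thus $w_j$ is almost an eigenvector of $B$. Indeed, $Bw_j-jw_j=E_{k'}K(w_j-v_j)$ has norm at most $N\eta^5$. As $\|F\|\le1$ and $0\le j\le T$, telescoping over $LT$ steps yields
\[
\big\|F^{LT}w_j-(1-j/T)^{LT}w_j\big\|\le LN\eta^5.
\]
Finally, $(1-j/T)^{LT}\le\eta^j$ and $v_0=Zu$. Together with \eqref{eq:decomp} and \eqref{eq:vw}, we obtain
\[
\|F^{LT}u-Zu\|\le\eta+(N+1)LN\eta^5+\eta^5+\sum_{j\ge1}\eta^j\le4\eta,
\]
where we used $N+1\le1/\eta$, $L\le1/\eta$, and $\eta\le1/4$.
\end{proof}

\section{Simulating \texorpdfstring{$\QAC^0$}{QAC0} with Threshold Circuits}\label{sec:sim}

We first describe the acceptance probability by low-degree polynomials with one extra variable per gate. We then evaluate this description with threshold gates.

\subsection{One Bit per Gate}

Fix a circuit in normal form. For $0\le t\le d$, define
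\[
k_t=\lambda^{3(d-t)},\qquad\theta_t=\lambda k_t,\qquad T_t=2\lambda^4k_t.
\]
For $t\ge1$, these are the parameters of Lemma~\ref{lem:gate} with $k=k_t$ and $k'=k_{t-1}$. The \emph{mass} of a polynomial is the sum of the absolute values of its coefficients.

\begin{theorem}\label{thm:poly}
There are real polynomials $f_{\mathrm{out}}$ and $f_g$, one for each gate $g$, in the variables $x_1,\ldots,x_n$ and $(a_g)_g$, with the following properties.
\begin{enumerate}
\item Each has degree at most $\Delta$ and mass at most $2^\Delta$, where $\Delta=\lambda^{O(d^2)}$.
\item If $g$ is in layer $t$, then $f_g$ depends only on $x$ and on the variables of gates in layers before $t$.
\item Call a Boolean assignment $(x,a)$ \emph{admissible} if, for every $t$ and every gate $g$ in layer $t$,
\[
a_g=1\implies f_g(x,a)\le\theta_t+\tfrac12,\qquad a_g=0\implies f_g(x,a)\ge\theta_t-\tfrac12.
\]
Then every admissible assignment satisfies $|f_{\mathrm{out}}(x,a)-\acc(x)|\le\eps$.
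\end{enumerate}
\end{theorem}

\begin{proof}
Let $U_0=X^{x_1}\otimes\cdots\otimes X^{x_n}\otimes I$ and $U_t=G_t\cdots G_1U_0$. For a projector $Q$ on a single qubit $i$, put $A_t(Q)=U_t^\dagger QU_t$. Then $\acc(x)=\bra{\mathbf0}A_d(Q^{\mathrm{out}})\ket{\mathbf0}$.

For a gate $g$ in layer $t$, let
\[
K_g=\sum_{i\in g}A_{t-1}(I-P_{g,i}),\qquad R_g=I-2[K_g=0].
\]
For each fixed $x$, the operator $K_g$ has the form studied in Section~\ref{sec:gate}. If $i\in g$, the other gates of layer $t$ cancel in $G_tQG_t$, so
\begin{equation}\label{eq:exact}
A_t(Q)=R_g\,A_{t-1}(Q)\,R_g.
\end{equation}
If no gate of layer $t$ contains $i$, then $A_t(Q)=A_{t-1}(Q)$.

\medskip\noindent\emph{Construction.}
We define polynomials $\widehat A_t(Q)$ whose coefficients are Hermitian operators supported on the range of $E_{k_t}$. Start with
\[
\widehat A_0(Q)=E_{k_0}\big((1-x_i)Q+x_iXQX\big)E_{k_0},
\]
where $x_i$ is read as $0$ if $i$ is an ancilla. For a gate $g$ in layer $t$, put
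\[
\widehat B_g=\sum_{i\in g}\widehat A_{t-1}(I-P_{g,i}),\qquad
Y_g=\Big(I-2a_g\big(I-\widehat B_g/T_t\big)^{LT_t}\Big)E_{k_t}.
\]
For $Q$ acting on a qubit of $g$, let $\widehat A_t(Q)=Y_g^\dagger\widehat A_{t-1}(Q)Y_g$. For a qubit in no gate of layer $t$, let $\widehat A_t(Q)=E_{k_t}\widehat A_{t-1}(Q)E_{k_t}$. Finally, define
\[
f_g=\bra{\mathbf0}\widehat B_g\ket{\mathbf0},\qquad f_{\mathrm{out}}=\bra{\mathbf0}\widehat A_d(Q^{\mathrm{out}})\ket{\mathbf0}.
\]
These are real polynomials, and property 2 is immediate.

\medskip\noindent\emph{Degree and mass.}
Extend the notion of mass to operator coefficients by using operator norms. It is then subadditive and submultiplicative. Let $m=LT_1=\lambda^{O(d)}$, which bounds every exponent $LT_t$ with $t\ge1$. Each $\widehat A_0(Q)$ has degree at most $1$ and mass at most $3$.

Suppose that every $\widehat A_{t-1}(Q)$ has degree at most $b\ge1$ and mass at most $w\ge1$. Then $Y_g$ has degree at most $mb+1$ and mass at most $3(2Nw)^m$. Hence $\widehat A_t(Q)$ has degree at most $(2m+3)b$ and mass at most $9w(2Nw)^{2m}$. After $d$ layers, the degree is at most $O(m)^d$ and the logarithm of the mass is at most $O(m)^d\log N$. This gives property 1.

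\medskip\noindent\emph{Accuracy.}
Fix an admissible $(x,a)$ and put $e_t=(32LN)^t\eta$. By \eqref{eq:L}, $e_t\le\eps$ for all $t\le d$. We prove by induction that
\begin{equation}\label{eq:inv}
\big\|\widehat A_t(Q)-E_{k_t}A_t(Q)E_{k_t}\big\|\le e_t
\end{equation}
for every single-qubit projector $Q$. The case $t=d$ implies property 3. For $t=0$ the left side is zero, and the inductive step is immediate for a qubit in no gate of layer $t$.

Let $g$ be a gate in layer $t$. Write $E=E_{k_t}$, $E'=E_{k_{t-1}}$, $T=T_t$, and $B_g=E'K_gE'$. By induction,
\[
\|\widehat B_g-B_g\|\le\delta:=Ne_{t-1},\qquad\text{and}\qquad L\delta=e_t/32\le1/32.
\]
In particular, $f_g(x,a)$ is within $1/2$ of $\mu_g=\bra{\mathbf0}K_g\ket{\mathbf0}$.

If $a_g=0$, admissibility gives $\mu_g\ge\theta_t-1$. Here $Y_g=E$, so the first part of Lemma~\ref{lem:gate} gives $\|Y_g-R_gE\|\le2\eta$.

If $a_g=1$, then $\mu_g\le\theta_t+1$ and the second part applies. In particular $\|I-B_g/T\|\le1$, so $\|I-\widehat B_g/T\|\le1+\delta/T$. Telescoping gives
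\[
\big\|(I-\widehat B_g/T)^{LT}-(I-B_g/T)^{LT}\big\|\le LT\cdot\frac\delta T\Big(1+\frac\delta T\Big)^{LT}\le2L\delta.
\]
Since $\eta\le e_t/128$, in both cases we have
\[
\|Y_g-R_gE\|\le8\eta+4L\delta\le e_t/5,\qquad\text{and hence}\qquad\|Y_g\|\le2.
\]

Now let $Q$ act on a qubit of $g$. As $E'Y_g=Y_g$, the induction hypothesis gives
\[
\big\|\widehat A_t(Q)-Y_g^\dagger A_{t-1}(Q)Y_g\big\|\le4e_{t-1}.
\]
Replacing both copies of $Y_g$ by $R_gE$ changes $Y_g^\dagger A_{t-1}(Q)Y_g$ by at most $3e_t/5$ in norm. By \eqref{eq:exact}, the result is $EA_t(Q)E$. The total error is at most $4e_{t-1}+3e_t/5\le e_t$, which proves \eqref{eq:inv}.
\end{proof}

\begin{remark}
The proof is also an algorithm. Given $x$, evaluate the matrices layer by layer and set $a_g=1$ exactly when $f_g\le\theta_t$. The matrices have dimension at most $(N+1)^{k_0}$. For fixed $d$, this estimates $\acc(x)$ to within $\eps$ using $2^{\polylog(N/\eps)}$ arithmetic operations and comparisons.
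\end{remark}

\subsection{From Polynomials to Threshold Gates}

Computing the monomials and the thresholds in separate layers would give depth $2d+2$. We merge them by a standard device: any function of a small integer linear form is a linear combination of thresholds of that form (see \cite{HMPST93}). The following statement implies Theorem~\ref{thm:intro-sim}.

\begin{theorem}\label{thm:sim}
For every $d\ge1$ there is a constant $c_d=2^{O(d)}$ with the following property. Given a depth-$d$ $\QAC$ circuit on $N\ge2$ qubits, $\eps\in(0,1/2]$, and $\tau\in[0,1]$, there is a threshold circuit of depth $d+2$ and size
\[
\exp\big(O_d(\log^{c_d}(N/\eps))\big)
\]
that outputs $1$ whenever $\acc(x)\ge\tau+2\eps$ and outputs $0$ whenever $\acc(x)\le\tau-2\eps$.
\end{theorem}

\begin{proof}
Take the polynomials of Theorem~\ref{thm:poly}, and enlarge $\Delta$ if necessary so that $\theta_t\le2^\Delta$ for all $t$. Each polynomial has at most $\nu=((d+1)N+1)^\Delta$ monomials. Let $\rho=\lceil\nu/\eps\rceil$ and round every coefficient to the nearest multiple of $1/\rho$. The resulting polynomials $\tilde f_g,\tilde f_{\mathrm{out}}$ differ from the originals by at most $\eps/2$ on Boolean inputs.

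Proceeding layer by layer, set $a_g(x)=1$ exactly when $\tilde f_g(x,a(x))\le\theta_t$. Then $(x,a(x))$ is admissible, so $|\tilde f_{\mathrm{out}}(x,a(x))-\acc(x)|\le3\eps/2$. It suffices to decide whether $\tilde f_{\mathrm{out}}(x,a(x))\ge\tau$.

Call a function of $x$ a \emph{$t$-form of cost $W$} if it is an integer linear combination, with coefficients of total modulus at most $W$, of the constant $1$ and of functions computed by threshold circuits of depth at most $t$ and size at most $W$. If $\ell$ is such a form, then $|\ell|\le W$. Moreover, each test $1_{\ell\ge v}$ has a threshold circuit of depth $t+1$ and size $O(W^2)$: use repeated wires for the coefficients and negations for their signs.

We claim that every monomial of degree at most $\Delta$ in $x$ and the bits $a_g(x)$ of layers $1,\ldots,t$ is a $(t+1)$-form of cost $W_t$, where $W_0=\Delta$ and
\begin{equation}\label{eq:cost}
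\log W_t\le O(\Delta)\cdot(\log W_{t-1}+\log\rho+\Delta).
\end{equation}
For $t=0$, a nonconstant monomial is a single AND gate.

For $t\ge1$, write the factors of the monomial as $1_{\ell_1\ge0},\ldots,1_{\ell_s\ge0}$ with $s\le\Delta$. For a factor $x_i$ we use $x_i-1$. For a factor $a_g$ in layer $t'\le t$ we use $\rho\theta_{t'}-\rho\tilde f_g$. By induction, each $\ell_j$ is a $t$-form of cost $W=O(\rho2^\Delta W_{t-1})$. Then
\[
\ell=\sum_{j=1}^s(2W+1)^{j-1}\ell_j
\]
is a $t$-form of cost $W'=(2W+1)^\Delta$, and its value determines every $\ell_j$. So the monomial equals $\varphi(\ell)$ for some $\varphi\colon\{-W',\ldots,W'\}\to\{0,1\}$. The identity
\[
\varphi(\ell)=\varphi(-W')+\sum_{v=-W'+1}^{W'}\big(\varphi(v)-\varphi(v-1)\big)\,1_{\ell\ge v}
\]
exhibits it as a $(t+1)$-form of cost $O(W'^2)$. This proves the claim.

Consequently $\rho\tilde f_{\mathrm{out}}(x,a(x))$ is a $(d+1)$-form, and one more threshold gate gives the output. By \eqref{eq:cost}, the logarithm of the total size is $\lambda^{O(d^3)}$. Since $\lambda=O_d(\log^{q_d+1}(N/\eps))$ with $q_d=2^{O(d)}$, the size bound follows.
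\end{proof}

\subsection{The Power of Copies}

We now prove Theorem~\ref{thm:intro-equal} and Corollary~\ref{cor:intro-classes}.

\begin{theorem}\label{thm:equal}
For a language $\mathcal L$, the following are equivalent.
\begin{enumerate}
\item $\mathcal L\in\qp\TC^0$.
\item $\mathcal L$ is a quasi-polynomial projection of a language in $\TC^0$.
\item $\mathcal L$ is a quasi-polynomial projection of a language in $\EQAC^0$.
\item $\mathcal L\in\qp\EQAC^0\circ\Copy$.
\item $\mathcal L\in\qp\BQAC^0\circ\Copy$.
\end{enumerate}
\end{theorem}

\begin{proof}
To get 2 from 1, choose a strictly increasing quasi-polynomial $s(n)\ge n$ that bounds the circuit size. The strings of length $s(n)$ whose first $n$ bits lie in $\mathcal L$ form a language in $\TC^0$, and $\mathcal L$ is a projection of it.

Item 3 follows from 2 by Fact~\ref{fact:gmw}, since $f$ is a projection of $f^{\uparrow m}$. Item 4 follows from 3, because the bits of a projection can be taken from distinct copies of the input or from ancillas. Item 5 is immediate from 4.

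Finally, assume 5. Apply Theorem~\ref{thm:sim} with $\tau=1/2$ and $\eps=1/12$, regarding all the copies as the input. Then connect every copy of $x_i$ to the same variable. The resulting threshold circuit decides $\mathcal L$. Its size is $2^{\polylog(N)}$ with $N=2^{\polylog(n)}$, which is quasi-polynomial in $n$.
\end{proof}

\begin{corollary}\label{cor:classes}
If $\mathcal C$ is closed under quasi-polynomial projections, then the containments $\TC^0\subseteq\mathcal C$, $\EQAC^0\subseteq\mathcal C$, and $\BQAC^0\subseteq\mathcal C$ are equivalent.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:equal}, each of the three classes has closure $\qp\TC^0$ under these projections.
\end{proof}

\section{The Gap at Polynomial Size}\label{sec:ddh}

In this section we show that, under a hardness assumption, Theorem~\ref{thm:sim} cannot be improved to polynomial size. The idea is to run a hard quantum computation on polylogarithmically many qubits, where fanout is available. This way of scaling down was used for pseudorandom unitaries in \cite{FPVY25}.

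For each large $k$, fix a $k$-bit prime $p$ and an element $g\in\mathbb Z_p^*$ of prime order $q\ge5$. Define $\DDH_k(h_1,h_2,h_3)=1$ if $h_s\equiv g^{\alpha_s}\pmod p$ for some exponents with $\alpha_3\equiv\alpha_1\alpha_2\pmod q$, and $0$ otherwise. We assume only worst-case hardness, which is weaker than the usual cryptographic assumption \cite{Bon98}.

Let $\DDH_k^*$ be the variant in which repeated squares are part of the input. It takes $k$-bit numbers $h_{s,j}$ for $s\in\{1,2,3\}$ and $0\le j\le k$. It outputs $1$ if $h_{s,j+1}\equiv h_{s,j}^2\pmod p$ for all $s$ and $j<k$, and $\DDH_k(h_{1,0},h_{2,0},h_{3,0})=1$. A circuit for $\DDH_k^*$ gives one for $\DDH_k$ with $\poly(k)$ extra gates.

The next lemma assembles known techniques \cite{Kit95,CW00,HS05}. We prove it in Appendix~\ref{app:ddh}.

\begin{lemma}\label{lem:ddh}
The family $(\DDH_k^*)_k$ is in $\BQNCwf$.
\end{lemma}

\begin{theorem}\label{thm:ddh}
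Suppose that, for some choice of the groups and some $\gamma>0$, the function $\DDH_k$ requires Boolean circuits of size $2^{k^\gamma}$ for infinitely many $k$. Then for every $c\ge1$ there is a language in $\BQAC^0$ with no Boolean circuits of size $2^{\log^cn}$.
\end{theorem}

\begin{proof}
Put $\beta=\gamma/(c+1)$ and $n_k=\lceil2^{k^\beta}\rceil+k$. For large $k$, let the language at length $n_k$ apply $\DDH_k^*$ to the first $3k(k+1)$ bits. It is empty at all other lengths.

Since $k\le\log^{1/\beta}n_k$, the circuit of Lemma~\ref{lem:ddh} has size $\polylog(n_k)$. By Fact~\ref{fact:gmw}, each of its fanout gates has an exact constant-depth $\QAC$ implementation of size $\poly(n_k)$. So the language is in $\BQAC^0$.

Circuits of size $2^{\log^cn}$ for this language would compute $\DDH_k$ in size $2^{(k^\beta+1)^c}+\poly(k)$. Since $\beta c<\gamma$, this is less than $2^{k^\gamma}$ for all large $k$, a contradiction.
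\end{proof}

This proves Theorem~\ref{thm:intro-ddh}. Without the padding, the same function separates copies from fanout.

\begin{corollary}\label{cor:fanout}
If $\BQNCwf\subseteq\qp\BQAC^0\circ\Copy$, then $\DDH_k$ has Boolean circuits of size $2^{\polylog(k)}$ for every choice of the groups.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:ddh} and Theorem~\ref{thm:equal}, the hypothesis puts $\DDH^*$ in $\qp\TC^0$.
\end{proof}

\appendix

\section{Deferred Proof From Section~\ref{sec:ddh}}\label{app:ddh}

\begin{proof}[Proof of Lemma~\ref{lem:ddh}]
We use two known facts. Iterated addition, iterated multiplication, and division with remainder are in $\TC^0$ \cite{HAB02}. Constant-depth polynomial-size circuits with fanout compute threshold gates exactly \cite{TT16}, and hence compute any $\TC^0$ function exactly and without garbage. The measurements below can be deferred to the end.

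First check the squaring relations. Also check that $h_{s,0}^q\equiv1\pmod p$ for each $s$, by multiplying the $h_{s,j}$ selected by the binary digits of $q$. Reject if any check fails. Otherwise $h_{s,j}\equiv g^{\alpha_s2^j}$ for some exponents $\alpha_1,\alpha_2,\alpha_3$. Put $\alpha_0=1$ and hardwire $h_{0,j}=g^{2^j}\bmod p$.

For each $0\le s\le3$ and $0\le j\le k$, prepare $2k$ qubits $z_{s,j,r}$ in the state $\ket+$. Compute
\[
\prod_{s,j,r}h_{s,j}^{\,z_{s,j,r}}\bmod p
\]
into a fresh register, and never touch that register again. It records $\sum\alpha_s2^jz_{s,j,r}$ modulo $q$. By orthogonality of the characters of $\mathbb Z_q$, the reduced state of the $z$ qubits is a uniform mixture over $u\in\mathbb Z_q$ of product states. In the state indexed by $u$, qubit $z_{s,j,r}$ is
\[
\frac{\ket0+e^{2\pi\mathrm i\,2^j\omega_s}\ket1}{\sqrt2},\qquad\text{where }\omega_s=\frac{u\alpha_s\bmod q}q.
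\]

Fix $u$ and $s$, and write $\omega=\omega_s$. For each $j$, measure $k$ of the qubits in the $X$ basis and $k$ in the $Y$ basis. Except with probability $2^{-\Omega(k)}$, the two outcome counts determine a multiple $t_j$ of $1/16$ with
\[
2^j\omega\equiv t_j+\xi_j\pmod1,\qquad|\xi_j|<1/8.
\]
Any function of two counts bounded by $k$ is in $\TC^0$.

Let $b_j\in[-1/2,1/2)$ be congruent to $t_{j+1}-2t_j$ modulo $1$. Since $|2\xi_j-\xi_{j+1}|<1/2$, we have $b_j=2\xi_j-\xi_{j+1}$. Telescoping gives
\[
\omega\equiv t_0+\sum_{j=0}^{k-1}2^{-j-1}b_j+2^{-k}\xi_k\pmod1.
\]
The last term is smaller than $1/(8q)$ in absolute value. So multiplying the other terms by $q$, rounding, and reducing modulo $q$ recovers $v_s=u\alpha_s\bmod q$. All of this is in $\TC^0$.

Accept if $v_0v_3\equiv v_1v_2\pmod q$. Since $v_0v_3-v_1v_2\equiv u^2(\alpha_3-\alpha_1\alpha_2)$, the answer is correct unless $u=0$ or an estimate failed. The error is at most $1/5+o(1)$.
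\end{proof}

\section{Fewer Copies for Threshold Gates}\label{app:copies}

The construction in \cite{GMW26a} tests every Hamming weight separately. For a threshold function, logarithmically many tests at different scales are enough. A related construction is the single-copy circuit of Gretta, Gupta, and Joshi \cite{GGJ26}, which computes majority on most inputs. Our only quantum tool here is the parallel $W$ test of \cite{GMW26a}.

\begin{fact}[{\cite[Appendix C.1]{GMW26a}}]\label{fact:w}
For all constants $a,b\ge1$ there is a constant-depth polynomial-size $\QAC$ circuit that, on one copy of $y\in\{0,1\}^n$, outputs $n\lceil\log^an\rceil$ bits. For large $n$, their joint distribution is within total variation distance $2^{-\log^bn}$ of independent bits with mean $(1-2|y|/n)^2$.
\end{fact}

\begin{theorem}\label{thm:copies}
For every constant $c\ge1$, all large $n$, and every $1\le k\le n$, a constant-depth polynomial-size $\QAC$ circuit computes $\mathsf{Th}_{\ge k}$ on $n$ bits from $n/\log^cn$ copies of the input, with error at most $2^{-\log^cn}$ on every input.
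\end{theorem}

\begin{proof}
Put $s=|x|-k+1$, so that we must decide whether $s\ge1$. Let $j$ range over $0,\ldots,\lceil\log n\rceil$. If $s\le0$, then $|s-2^j|\ge2^j$ for every $j$. If $s\ge1$, then $|s-2^j|\le2^j/3$ for some $j$.

For each $j$, append to $x$ a fixed string of length $5n$ and weight $3n-k+1-2^j$. The resulting string $y\in\{0,1\}^{6n}$ has $|y|-3n=s-2^j$. So Fact~\ref{fact:w}, applied to $y$, produces bits with mean $((s-2^j)/(3n))^2$.

Let $t=\lceil\log^{c+1}n\rceil$, and draw $R_j=\lceil t(3n/2^j)^2\rceil$ such bits. Test $j$ passes if fewer than $t/2$ of them are $1$. This comparison is exactly computable by Fact~\ref{fact:gmw}. The circuit outputs the OR of all the tests.

Suppose first that the bits are exactly independent. If $s\le0$, the expected number of ones is at least $t$ in every test. If $s\ge1$, it is at most $(t+1)/9$ in some test. By the Chernoff bound and a union bound, the error is $O(\log n)\cdot2^{-\Omega(t)}$.

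The tests use $\sum_jR_j=O(n^2t)$ bits in total, and one copy of $x$ supplies at least $n\log^an$ of them. With $a=2c+3$, the number of copies is $O(nt/\log^an+\log n)\le n/\log^cn$. With $b=c+1$, the deviation from independence adds at most $n\cdot2^{-\log^{c+1}n}$ to the error. The total error is below $2^{-\log^cn}$ for large $n$.
\end{proof}

\end{document}
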